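\documentclass[preprint,pra,amsmath]{revtex4}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\jb}[1]{\langle #1\rangle}
\begin{document}

\title{Zero Energy Ground States of $N$--Particle Systems with Resonant Subsystems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ particles in $\R^3$ with short--range pair potentials of arbitrary sign. For $N=3$ and $N=4$ we prove that a square integrable ground state at zero energy exists if and only if the system has a virtual level and no subsystem of $N-1$ particles has one. For general $N$ we give a necessary and sufficient condition, provided that among proper subsystems only pairs and triples have zero energy resonances. A 6--particle example shows that this proviso cannot be dropped. The non--existence part needs no fall off of the attraction between clusters, and its condition on the repulsion is optimal on the Lorentz scale. We also prove that four particles with essential spectrum $[0,\infty)$ have finitely many negative eigenvalues. This disproves Gridnev's conjecture of a ``true'' 4--body Efimov effect.
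\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

Gridnev \cite{g0,g1} proved that three particles in $\R^3$ have no square integrable ground state at zero energy if one pair has a zero energy resonance. In that theorem all potentials are attractive and the potential of the resonant pair falls off exponentially. In the opposite direction, $N\ge3$ particles at the coupling constant threshold do have such a state if no proper subsystem has a virtual level \cite{g1,g2}. Barth, Bitter and Vugalter \cite{bbv} proved this for general short--range potentials and obtained decay rates. These results leave open the resonant 3--body case with potentials of both signs, and the effect of virtual levels in subsystems when $N\geq4$.

Here we settle the question for $N=3,4$, and for all $N$ when no proper subsystem of four or more particles has a resonance. Theorem~\ref{th:1} extends the result of \cite{g0} to any number of particles and to potentials of both signs. Theorem~\ref{th:2} supplies the converse. The obstruction to a zero energy ground state is a splitting into two clusters that are both at threshold, unless both are pairs. Thus a resonant pair by itself is an obstruction only for $N=3$. The last section shows that the criterion can fail for $N=6$ if a 4--particle subsystem has a resonance. We do not classify systems with such subsystems, and we leave open whether the criterion can fail for $N=5$.

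The same proof shows that the negative spectrum is finite. For $N\geq4$ this was known when subsystems of at most $N-2$ particles have no virtual levels \cite{g3,bbv}, and when all proper subsystems with virtual levels lie inside the clusters of one two--cluster partition \cite{vz}. Conjecture~1 in \cite{g3} predicts infinitely many bound states of four particles if $\{1,2\}$, $\{1,2,3\}$ and $\{1,2,4\}$ are at critical coupling. We show that it is false. (In two dimensions, with 3--body forces, a 4--body Efimov effect does occur \cite{rs}.)

The use of positivity to bound the ground state from below comes from \cite{g0}. The passage from a Hardy inequality at infinity to decay at threshold is Agmon's method \cite{agmon} in the form of \cite{bbv}, and localization arguments of our type go back to Vugal'ter and Zhislin \cite{vz}. The main new step is Lemma~\ref{lem:5}, a Hardy inequality that allows overlapping subsystems with virtual levels.

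\section{Zero Energy Solutions and Resonant Pairs}\label{sec:2}

We consider
\begin{equation}
H=H_0+\sum_{i<j}V_{ij}(r_i-r_j),\qquad V_{ij}\in L^2(\R^3)+L^\infty(\R^3)\ \text{real},
\end{equation}
with arbitrary masses and with the center of mass removed. In Jacobi coordinates $H_0=-\Delta_\xi$, $\xi\in\R^{3N-3}$. We write $d_{ij}=|r_i-r_j|$ and $\jb{\xi}=(1+|\xi|^2)^{1/2}$. A cluster, or subsystem, $S$ has the internal coordinate $\xi_S$ and the Hamiltonian $H_S$. For a partition $a=\{S_1,\dots,S_k\}$ we have $\xi=(\xi_{S_1},\dots,\xi_{S_k},y)$ with $y\in\R^{3k-3}$, and
\[
H=H_a+I_a,\qquad H_a=\sum_j H_{S_j}-\Delta_y ,
\]
where $I_a$ is the interaction between the clusters.

A cluster is \emph{critical} (has a virtual level) if $H_S\ge0$ and $H_S-\varepsilon\jb{\xi_S}^{-2}\ngeq0$ for every $\varepsilon>0$. It is \emph{bound} if $H_S\geq0$ and zero is an eigenvalue. Bound clusters are critical. A critical cluster that is not bound is \emph{resonant}. A single particle counts as bound and critical. A \emph{positive solution} is a continuous $\varphi>0$ in $H^1_{loc}$ with $H_S\varphi=0$.

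Operator inequalities are meant as forms on real functions. An inequality holds \emph{at infinity} if it holds on functions supported outside some ball. The letters $C,c$ denote positive constants, and $\zeta$ is a radial Lipschitz cutoff equal to $0$ for $|\xi|\le R$ and to $1$ for $|\xi|\ge2R$.

We use the following standard facts \cite{simon,cfks}. The potential is in the Kato class, so the Feynman--Kac formula holds and $e^{-tH}$ maps nonzero non--negative functions to continuous strictly positive ones. Ground states are unique and positive, and $L^2$ solutions are eigenfunctions. Positive solutions obey Harnack's inequality and local equicontinuity estimates, uniformly under uniformly bounded changes of the potential. If $\sum J_k^2=1$, the IMS formula reads $H=\sum J_kHJ_k-\sum|\nabla J_k|^2$. If $(H+U)u=0$ with bounded $U$, then
\begin{equation}\label{agmon}
(Gu,(H+U)Gu)=\int|\nabla G|^2u^2
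\end{equation}
for Lipschitz $G$ of compact support, and for bounded Lipschitz $G$ if $u\in L^2$.

\begin{lemma}\label{lem:1}
Let $H$ be critical and $\kappa>0$. Suppose that $H\ge\alpha^2|\xi|^{-2}$ at infinity for every $\alpha\in(0,\kappa)$.

(a) There is a positive solution $\varphi$ with $\jb\xi^{\alpha-1}\varphi\in L^2$ for all $\alpha<\kappa$. In particular, $H$ is bound if $\kappa>1$.

(b) Let $H\ge w$ on functions supported in $|\xi|\geq R$, where $|w|\le C|\xi|^{-2}$. If $|G|+|\xi||\nabla G|=O(|\xi|^\alpha)$ for some $\alpha<\kappa$, then
\[
\int_{|\xi|\ge2R}\bigl(wG^2-|\nabla G|^2\bigr)\varphi^2\le C\sup_{R\le|\xi|\le2R}\bigl(G^2+|\nabla G|^2\bigr)
\]
with $C$ independent of $G$.
\end{lemma}
\begin{proof}
Since $\jb\xi^{-2}$ is relatively compact, $H-\varepsilon\jb\xi^{-2}$ has a ground state $u_\varepsilon>0$ with energy in $[-\varepsilon,0)$. Normalize it by $u_\varepsilon(0)=1$. Along a sequence $\varepsilon\to0$ these functions converge locally uniformly to a positive solution $\varphi$. Let $0<\alpha<\alpha'<\kappa$ and take $R$ large. Using (\ref{agmon}) with the weight $\zeta\min(|\xi|,L)^\alpha$ and letting $L\to\infty$ gives
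\[
(\alpha'^2-\alpha^2-\varepsilon)\int_{|\xi|\ge2R}|\xi|^{2\alpha-2}u_\varepsilon^2\le C\int_{|\xi|\le2R}u_\varepsilon^2 .
\]
Fatou's lemma yields (a). For (b) apply (\ref{agmon}) to $\varphi$ with the weight $\zeta G$ cut off at $|\xi|\sim L$. By (a), the error due to this cutoff vanishes as $L\to\infty$.
\end{proof}

In the rest of this section we require
\begin{itemize}
\item[R1] $V_{ij}\in L^2_{loc}(\R^3)$ and $|V_{ij}(r)|\le b|r|^{-2-\delta}$ for $|r|\ge b$, where $b>0$ and $0<\delta<1$.
\end{itemize}
The Ruelle--Simon partition of unity \cite{cfks} consists of functions $J_a$, labeled by two--cluster partitions, with $|\nabla J_a|\le C\jb\xi^{-1}$. On $\operatorname{supp}J_a\cap\{|\xi|>1\}$ all distances between the two clusters exceed $c|\xi|$. So under R1
\begin{equation}\label{rs}
H\ge\sum_aJ_aH_aJ_a-C\jb\xi^{-2}\quad\text{at infinity.}
\end{equation}
For bounded potentials this holds everywhere.

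The next lemma is classical, cf.\ \cite{ks}.

\begin{lemma}\label{lem:2}
A critical pair $h=-\Delta_x+V$ is resonant and has a positive solution $\varphi=|x|^{-1}+O(|x|^{-1-\delta})$, $|x|\to\infty$. Put $\varphi^R(x)=R\varphi(Rx)$ and $V^R(x)=R^2V(Rx)$. As $R\to\infty$,
\[
\varphi^R\to|x|^{-1},\qquad\nabla\varphi^R\to\nabla|x|^{-1},\qquad V^R\to0
\]
in $L^1_{loc}$, and $V^R\varphi^R$ tends to $-4\pi$ times the Dirac measure. All four limits are locally uniform for $x\ne0$.
\end{lemma}
\begin{proof}
Lemma~\ref{lem:1} applies with $\kappa=1/2$. Harnack's inequality on the scale $|x|$ then gives $\varphi=o(|x|^{-1/2})$. For large $|x|$ the functions $|x|^{-1/2}$ and $|x|^{-1}-|x|^{-1-\delta/2}$ are supersolutions, and $|x|^{-1}+|x|^{-1-\delta/2}$ is a subsolution. The maximum principle gives $c\le\jb x\varphi\le C$. Hence $V\varphi$ is integrable and $O(|x|^{-3-\delta})$, and $\varphi=-(4\pi|\cdot|)^{-1}*(V\varphi)$. After normalization, the asymptotics and the limits follow from this formula and R1. A normalized ground state would obey the same lower bound $c\jb{x}^{-1}$, so none exists.
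\end{proof}

For the purposes of Hardy's inequality a resonant pair counts as one dimension instead of three.

\begin{lemma}\label{lem:3}
Let $h_1,\dots,h_m$ be Hamiltonians of resonant pairs in the variables $x_1,\dots,x_m$, where $m\geq0$. Let $y\in\R^n$ with $n\ge3$, and put $z=(x_1,\dots,x_m,y)$, $\kappa=(n+m-2)/2$. Then for $K\ge1$ and $s=(|z|^2+K)^{1/2}$
\[
h_1+\dots+h_m-\Delta_y\ge(\kappa^2-Cs^{-\delta})\,s^{-2},
\]
with $C$ independent of $K$.
\end{lemma}
\begin{proof}
Let $\varphi_j$ be as in Lemma~\ref{lem:2}, let $\Phi=\prod\varphi_j(x_j)$, and set
\[
\beta_j(x)=\frac1{|x|^3\varphi_j(x)^2}\int_0^{|x|}t^2\varphi_j(tx/|x|)^2\,dt=1+O(\jb x^{-\delta}).
\]
Then $\operatorname{div}(\varphi_j^2\beta_jx)=\varphi_j^2$. The field $X=(\beta_1x_1,\dots,\beta_mx_m,y)$ therefore satisfies $\operatorname{div}(\Phi^2X)=(n+m)\Phi^2$ and $|X|\le s(1+Cs^{-\delta})$. On $u=\Phi f$ the quadratic form equals $\int\Phi^2|\nabla f|^2$. Expanding $\int\Phi^2|\nabla f+\kappa s^{-2}fX|^2\ge0$ and integrating by parts gives
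\[
\int\Phi^2|\nabla f|^2\ge\int\Bigl[\kappa(n+m)-2\kappa\frac{X\cdot z}{s^2}-\kappa^2\frac{|X|^2}{s^2}\Bigr]\frac{u^2}{s^2}.
\]
The bracket is at least $\kappa^2-Cs^{-\delta}$.
\end{proof}

We also need a weak form of the Efimov effect \cite{efimov,yafaev,tamura}. We prove it in order to cover all masses and all potentials obeying R1. The trial function is built from Efimov's zero--range solution.

\begin{lemma}\label{lem:4}
If $N=3$ and the pairs $\{1,2\}$ and $\{1,3\}$ are resonant, then $H\ngeq0$. This remains true if particle $3$ is a fixed center.
\end{lemma}
\begin{proof}
Let $(x,y)$ and $(x',y')$ be the Jacobi coordinates of the two pairs. There is $\gamma\in(0,\pi/2)$ such that $|x|=|y'|\cos\gamma$ and $|y|=|y'|\sin\gamma$ whenever $x'=0$. The function $F_0(s,y)=|y|^{-1}\arctan(|y|/s)$ is harmonic in the half--space $s>0$ of $\R^4$ and smooth up to the boundary except at the origin. At $s=0$ we have $F_0=\pi/(2|y|)$ and $\partial_sF_0=-|y|^{-2}$.

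Let $\eta(|\xi|)$ equal $1$ on $[1,e^L]$ and fall to zero on $[1/2,1]$ and $[e^L,2e^L]$, with profiles that are fixed up to scaling. Put $F=\eta F_0(|x|,y)$, $F'=\eta F_0(|x'|,y')$ and
\[
u=\varphi^R_{12}(x)F,\qquad u'=\varphi_{13}^R(x')F'.
\]
Let $H^R$ be the Hamiltonian with potentials $V_{ij}^R$. It is unitarily equivalent to $R^2H$. On $\operatorname{supp}\eta$ at most one distance $d_{ij}$ is small at any point, so Lemma~\ref{lem:2} lets us take $R\to\infty$ at fixed $L$ in each term below. The symbol $O(1)$ refers to $L\to\infty$.

By Green's formula in the half--space,
\[
(u,H^Ru)=\int(\varphi^R_{12})^2|\nabla F|^2+o(1)\to4\pi\int|\nabla F|^2\,ds\,dy=8\pi^3L+O(1),
\]
and the same holds for $u'$. Next,
\[
(u',(H_0+V_{12}^R)u)=\int\nabla F\cdot\bigl(\varphi^R_{12}\nabla u'-u'\nabla\varphi_{12}^R\bigr)\to-\int\frac{F'}{|x||x'|}(\partial_s^2+\Delta_y)F .
\]
This limit is $O(1)$ by scaling, since its integrand vanishes where $\eta$ is constant. Finally, $(u',V^R_{23}u)\to0$ and
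\[
(u',V_{13}^Ru)\to-4\pi\int\eta^2\,\frac{\pi}{2|y'|}\,\frac{\gamma}{|y'|^2\sin\gamma\cos\gamma}\,dy'=-8\pi^3L\frac{2\gamma}{\sin2\gamma}+O(1).
\]
The energy of $u+u'$ thus tends to $16\pi^3L(1-2\gamma/\sin2\gamma)+O(1)$, which is negative for large $L$.
\end{proof}

\section{Main Result}\label{sec:3}

For a positive solution $\varphi_S$ let $M_S(r)=\int_{|\xi_S|\le r}\varphi_S^2$. For a single particle let $\varphi_S=M_S=1$. Recall that $V\in L^{3/2,1}(\R^3)$ means $\int_0^\infty m^{-1/3}V^*(m)\,dm<\infty$, where $V^*$ is the decreasing rearrangement. Potentials obeying R1 are in this class. The first theorem does not assume R1.

\begin{theorem}\label{th:1}
Let $H\ge0$ and let $\{A,B\}$ be a partition into two clusters. Suppose that $(V_{ij})_+\in L^{3/2,1}$ for $i\in A$, $j\in B$, and that $H_A$, $H_B$ have positive solutions with
\begin{equation}\label{test}
\int_1^\infty\frac{dr}{M_A(r)M_B(r)}=\infty .
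\end{equation}
Then zero is not an eigenvalue of $H$.
\end{theorem}

A resonant pair obeying R1 has $M_A(r)\le Cr$. So the theorem of \cite{g0} is the case $A=\{1,2\}$, $B=\{3\}$, with all $V_{ij}\le0$ and $V_{12}$ falling off exponentially.

For the converse we need two more requirements.
\begin{itemize}
\item[R2] $H_S\ge0$ for every proper subsystem. By the HVZ theorem this means $\sigma_{ess}(H)=[0,\infty)$, and it holds if $H\geq0$.
\item[R3] No proper subsystem of four or more particles is resonant.
\end{itemize}
Note that R3 is void for $N\le4$. For a cluster $S$ of at least two particles we define the effective dimension
\begin{equation}
\nu(S)=\min\,[\,3(k-1)+m\,].
\end{equation}
The minimum runs over all partitions of $S$ into $k\ge2$ critical clusters, and $m$ is the number of pairs among these clusters. We write $\nu$ for the value of the whole system. Always $\nu(S)\ge3$, and $\nu(S)\geq4$ if $S$ is a triple.

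\begin{theorem}\label{th:2}
Let $N\ge3$ and assume R1--3.

(a) Let $H\ge0$. Then zero is an eigenvalue of $H$ if and only if $H$ is critical and the particles cannot be split into two critical clusters, other than into two pairs. In this case $\nu\geq5$, and the ground state satisfies $\jb\xi^{\alpha-1}\psi\in L^2$ for all $\alpha<(\nu-2)/2$.

(b) If $N\ge4$, then $H$ has finitely many negative eigenvalues.
\end{theorem}

\begin{corollary}
Assume R1. If $N\in\{3,4\}$ and $H\ge0$, then zero is an eigenvalue if and only if $H$ is critical and no subsystem of $N-1$ particles is critical. If $N=4$ and $\sigma_{ess}(H)=[0,\infty)$, then the negative spectrum is finite.
\end{corollary}

We prove Theorem~\ref{th:1} now. Theorem~\ref{th:2} is proved at the end of the section, after three lemmas.

\begin{proof}[Proof of Theorem~\ref{th:1}]
Suppose that $H\psi=0$ with $0<\psi\in D(H_0)$. Let $a=\{A,B\}$, $I^\pm=\sum_{i\in A,j\in B}(V_{ij})_\pm$ and $H'=H_a+I^+$. The existence of positive solutions implies $H_A,H_B\ge0$. Hence $H'\ge-\Delta_y$ has no kernel, and $q:=H'\psi=I^-\psi\ge0$ is not zero.

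Let $f=f_0(\xi_A,\xi_B)g(y)$, where $g$ is the characteristic function of the unit ball and $f_0$ is that of $\{|\xi_A|,|\xi_B|\le1\}$. Then $e^{-H'}q\ge cf$. So for $0<\lambda<1$
\[
\psi\ge(H'+\lambda)^{-1}q\ge e^{-1}(H'+\lambda)^{-1}e^{-H'}q\ge c(H'+\lambda)^{-1}f .
\]
Taking norms and letting $\lambda\to0$ gives
\begin{equation}\label{fin}
\int_0^\infty t\,(f,e^{-tH'}f)\,dt<\infty .
\end{equation}

Next we remove $I^+$. In the Feynman--Kac formula for $(f,e^{-tH'}f)$ with $t\ge1$, fix the path of $(\xi_A,\xi_B)$. The paths of $y$, weighted by $g(y_0)g(y_t)$, have total mass $Z=(g,e^{t\Delta}g)\ge ct^{-3/2}$. After normalization, $y_s$ has the density
\[
Z^{-1}(e^{s\Delta}g)(e^{(t-s)\Delta}g)\le C\bigl(1+\min(s,t-s)\bigr)^{-3/2}.
\]
A probability density bounded by $K$ gives any translate of $V\geq0$ a mean of at most $K\int_0^{1/K}V^*$. At fixed internal coordinates, each term of $I^+$ is a translate of a fixed dilate of $(V_{ij})_+$. So the mean of $\int_0^tI^+ds$ is at most
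\[
C\sum_{i,j}\int_0^\infty\frac{ds}{(1+s)^{3/2}}\int_0^{C(1+s)^{3/2}}(V_{ij})_+^*(m)\,dm\le C\sum_{i,j}\int_0^\infty m^{-1/3}(V_{ij})_+^*(m)\,dm .
\]
This bound is finite and depends neither on $t$ nor on the fixed path. Jensen's inequality now gives
\[
(f,e^{-tH'}f)\ge ct^{-3/2}p(t),\qquad p(t):=(f_0,e^{-t(H_A+H_B)}f_0).
\]
By (\ref{fin}) and the boundedness of $p$,
\begin{equation}\label{fin2}
\int_0^\infty\lambda^{-1/2}\bigl(f_0,(H_A+H_B+\lambda)^{-1}f_0\bigr)\,d\lambda=\sqrt\pi\int_0^\infty t^{-1/2}p(t)\,dt<\infty .
\end{equation}

Let $\chi$ be a cutoff supported in the unit ball and equal to $1$ on the ball of radius $1/2$. For $r\ge2$ put $\lambda=r^{-2}$ and $u=\chi(\xi_A/r)\varphi_A\,\chi(\xi_B/r)\varphi_B$. By (\ref{agmon}),
\[
(u,(H_A+H_B+\lambda)u)\le Cr^{-2}M_A(r)M_B(r),
\]
while $(f_0,u)$ is a positive constant. By the Cauchy--Schwarz inequality the scalar product in (\ref{fin2}) is at least $cr^2/(M_A(r)M_B(r))$. Since $\lambda^{-1/2}|d\lambda|=2r^{-2}dr$, this contradicts (\ref{test}).
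\end{proof}

\begin{lemma}\label{lem:5}
Assume R1--2. Suppose that the resonant pairs are mutually disjoint, and that $\nu(S)\ge4$ for every critical proper subsystem of three or more particles. Then $H\ge\alpha^2|\xi|^{-2}$ at infinity for every $0<\alpha<\kappa:=(\nu-2)/2$.
\end{lemma}
\begin{proof}
Call a pair \emph{ordinary} if it is not resonant, and put
\[
U_\rho=\sum_{e\ \mathrm{ordinary}}d_e^{-2}\,\mathbf 1_{\{d_e\ge\rho\}} .
\]
We use induction on $N$ and prove the following claim together with the lemma.

\medskip
$(*)$ Suppose in addition that $H\ge0$, and that $N=2$, or $H$ is not critical, or $\nu\ge4$. Then $U_\rho\le CH+o(\rho^{-2})$ as $\rho\to\infty$.
\medskip

Here $o(\rho^{-2})$ is a multiple of the identity. For $N=2$ the lemma is Hardy's inequality. The claim $(*)$ is then clear, because either $U_\rho=0$ or $H\ge c\jb\xi^{-2}$. Now let $N\ge3$. Every proper subsystem satisfies the hypotheses of the lemma and of $(*)$.

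\emph{Step 1: a rough bound.} On $\operatorname{supp}J_a$ with $a=\{A,B\}$ and $|\xi|>1$, the function $U_\rho$ is at most the sum of the corresponding functions of $A$ and $B$ plus $C|\xi|^{-2}$. So (\ref{rs}) and $(*)$ for $A$ and $B$ give
\begin{equation}\label{rough}
H\ge-C|\xi|^{-2},\qquad U_\rho\le C_1H+C_2|\xi|^{-2}+o(\rho^{-2})
\end{equation}
outside a ball that does not depend on $\rho$.

\emph{Step 2: the Hardy inequality.} For $L\geq2$ there is a radial partition of unity, subordinate to shells $r\le|\xi|\le Lr$, with IMS error at most $C(\log L)^{-2}|\xi|^{-2}$. It is therefore enough to fix $L$ and prove the following: if $u$ is supported in such a shell and $\int u^2|\xi|^{-2}=1$, then $(u,Hu)\ge\kappa^2-o(1)$ as $r\to\infty$. We may assume that $(u,Hu)\le\kappa^2$. Note that $\|u\|\le Lr$.

Let $\theta=\theta(r)\to0$ so slowly that $(\theta r)^{-2-\delta}=o(r^{-2})$ and that the last term of (\ref{rough}) at $\rho=\theta r$ is $o(r^{-2})$. Then $\int U_{\theta r}u^2\le C$. Put
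\[
T_\rho=\{\xi:\ \rho/16\le d_e\le\rho\ \text{ for some ordinary pair } e\}.
\]
The interval $[\theta r,\sqrt\theta\, r]$ contains a growing number of disjoint intervals $[\rho/16,\rho]$. The sum of $\rho^{-2}\mathbf 1_{T_\rho}$ over these intervals is at most $U_{\theta r}$. So we can choose $\rho\in[\theta r,\sqrt\theta\, r]$ with
\begin{equation}\label{gap}
\rho^{-2}\int_{T_\rho}u^2=o(1).
\end{equation}

Take smooth functions with $f_1^2+f_2^2+f_3^2=1$ on $[0,\infty)$ and supports in $[0,1/8]$, $[1/2,\infty)$ and $[1/16,1]$, respectively. Apply the IMS formula with all products $\prod_ef_{j(e)}(d_e/\rho)$, where $e$ runs over the ordinary pairs. The error is at most $C\rho^{-2}\mathbf 1_{T_\rho}$, so it contributes $o(1)$ by (\ref{gap}). Products containing $f_3$ are supported in $T_\rho$. By (\ref{rough}) and (\ref{gap}) they contribute at least $-o(1)$ to the energy, and they contribute $o(1)$ to $\int u^2|\xi|^{-2}$. It remains to prove
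\begin{equation}\label{piece}
H\ge(\kappa^2-o(1))|\xi|^{-2}
\end{equation}
on the support, within the shell, of each product of $f_1$'s and $f_2$'s.

Fix such a product and let $\Gamma$ be the graph whose edges are the pairs carrying $f_1$. Edges of $\Gamma$ have length at most $\rho/8$, and all other ordinary pairs have $d_e\ge\rho/2$. Define a partition $a$ with three kinds of clusters:
\begin{itemize}
\item the components of $\Gamma$ with at least two vertices, which we call \emph{tight};
\item the resonant pairs whose particles are both isolated in $\Gamma$;
\item the remaining single particles.
\end{itemize}
Tight clusters have diameter $O(\rho)=o(r)$ and $N\geq3$, so $a$ has $k\ge2$ clusters.

Particles $i,j$ in different clusters satisfy $d_{ij}\ge3\rho/8$. This is clear if $\{i,j\}$ is ordinary. If $\{i,j\}$ is resonant, then one of the two particles, say $i$, has a neighbor $l$ in $\Gamma$. The pair $\{j,l\}$ is ordinary, because resonant pairs are disjoint, and it is not an edge of $\Gamma$. So $d_{ij}\ge\rho/2-\rho/8$. It follows that $|I_a|\le C\rho^{-2-\delta}=o(r^{-2})$, and we may replace $H$ by $H_a$ in (\ref{piece}).

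If some tight cluster $S$ is not critical, then $H_a\ge c\jb{\xi_S}^{-2}\ge c\rho^{-2}$, which is much larger than $r^{-2}$. Otherwise all clusters of $a$ are critical. Then no tight cluster is a pair, since such a pair would be ordinary. If $m$ clusters are pairs, then $3(k-1)+m\ge\nu$. Drop the non--negative Hamiltonians of the tight clusters and apply Lemma~\ref{lem:3} with $K=1$ to the remaining variables $z$. Since $|z|^2=|\xi|^2-O(\rho^2)$, we obtain (\ref{piece}).

\emph{Step 3: the claim $(*)$.} We first show that
\begin{equation}\label{outer}
|\xi|^{-2}\mathbf 1_{\{|\xi|\ge s\}}\le CH+o(s^{-2}),\qquad s\to\infty .
\end{equation}
This is immediate if $H$ is not critical. Let $\nu\ge4$ and $0<\varepsilon<1/2$. By Step~2, $H\ge(1-\varepsilon)|\xi|^{-2}$ outside a ball of some radius $R$. For $s>2R$ put
\[
\tau=\zeta\min(1,|\xi|/s)^{1+\varepsilon},\qquad\vartheta=2\arctan\tau .
\]
The IMS formula with $\sin\vartheta$ and $\cos\vartheta$, together with $H\ge0$, gives
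\[
H\ge(1-\varepsilon)|\xi|^{-2}\sin^2\vartheta-|\nabla\vartheta|^2 .
\]
For $|\xi|\ge s$ the right side equals $(1-\varepsilon)|\xi|^{-2}$. For $2R\le|\xi|\le s$ we have $|\nabla\vartheta|=(1+\varepsilon)|\xi|^{-1}\sin\vartheta$ and $\sin\vartheta\le2|\xi|/s$, so the right side is at least $-16\varepsilon s^{-2}$. For $|\xi|\le2R$ it is at least $-C_\varepsilon s^{-2-2\varepsilon}$. As $\varepsilon$ is arbitrary, (\ref{outer}) follows with $C=2$.

The function $U_\rho$ is supported in $|\xi|\ge2s$, where $s=c\rho$. Let $\chi^2+\tilde\chi^2=1$ be a radial partition of unity on the scale $s$, with $\chi=0$ for $|\xi|\le s$ and $\chi=1$ for $|\xi|\ge2s$. Since $H\ge0$,
\[
(\chi u,H\chi u)\le(u,Hu)+C\int_{|\xi|\ge s}u^2|\xi|^{-2}.
\]
Applying (\ref{rough}) to $\chi u$ and then using (\ref{outer}) proves $(*)$.
\end{proof}

The borderline value $\nu=4$ needs a finer estimate. We write $\ell=\log|\xi|$, and for $a=\{A,B\}$ we put $W_a=\sum_{i\in A,j\in B}(1+d_{ij})^{-2}$.

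\begin{lemma}\label{lem:6}
Assume R1 and let $\mu>0$. Suppose that at infinity
\[
H\ge cW_a-C|\xi|^{-2}\qquad\text{and}\qquad H_a\ge(\mu-C\ell^{-2})|\xi|^{-2}.
\]
Then $H\ge(\mu-C'\ell^{-2})|\xi|^{-2}$ at infinity.
\end{lemma}
\begin{proof}
Let $d=\min_{i\in A,j\in B}d_{ij}$ and fix $\sigma>0$ with $(1-2\sigma)(2+\delta)>2$. Let $\tau=0$ for $d\le|\xi|^{1-2\sigma}$ and $\tau=1$ for $d\ge|\xi|^{1-\sigma}$, and let $\tau$ be linear in $\ell^{-1}\log d$ in between. Put $\vartheta=(\pi/2-K/\ell)\tau$, where $K$ is a constant to be chosen. For large $|\xi|$ we have $\cos\vartheta\ge K/(2\ell)$ and
\[
|\nabla\vartheta|^2\le C_0\ell^{-2}W_a\mathbf 1_{\{\tau<1\}}+2K^2\ell^{-4}|\xi|^{-2},
\]
with $C_0$ independent of $K$. On the support of $\sin\vartheta$ we have $|I_a|\le\ell^{-2}|\xi|^{-2}$. By the IMS formula, at infinity
\[
H\ge(\mu-C\ell^{-2})|\xi|^{-2}\sin^2\vartheta+(cW_a-C|\xi|^{-2})\cos^2\vartheta-|\nabla\vartheta|^2 .
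\]
Where $\tau<1$ we have $W_a\geq|\xi|^{2\sigma-2}/4$, and so $cW_a-C|\xi|^{-2}\ge cW_a/2+\mu|\xi|^{-2}$. If $cK^2\ge8C_0$, the term $\frac c2W_a\cos^2\vartheta$ absorbs $C_0\ell^{-2}W_a$. Where $\tau=1$ we have $\cos^2\vartheta\le K^2\ell^{-2}$. In both regions the right side is at least $(\mu-C'\ell^{-2})|\xi|^{-2}$.
\end{proof}

\begin{lemma}\label{lem:7}
Under R1, every critical triple $S$ has a positive solution with $M_S(r)\le C\log r$ for $r\ge2$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:4} at most one pair is resonant. If none is, then $\nu(S)=6$ and the triple is bound by Lemmas~\ref{lem:5} and \ref{lem:1}.

Let $\{1,2\}$ be resonant and $a=\{\{1,2\},\{3\}\}$. The other two pairs satisfy $H_e\ge c(1+d_e)^{-2}$, so (\ref{rs}) gives $H_S\ge cW_a-C|\xi|^{-2}$ at infinity. By Lemmas~\ref{lem:3} and \ref{lem:6},
\[
H_S\ge w:=(1-C_1\ell^{-2})|\xi|^{-2}\quad\text{at infinity.}
\]
Apply Lemma~\ref{lem:1} with $\kappa=1$ and $G=|\xi|^{1-1/T}e^{C_1/\ell}$, where $T\ge2$. For large $R$ and $|\xi|\geq R$, the number $|\xi||\nabla G|/G=1-1/T-C_1\ell^{-2}$ lies in $[0,1]$. Hence $wG^2-|\nabla G|^2\ge T^{-1}G^2|\xi|^{-2}$, and
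\[
\int_{|\xi|\ge2R}|\xi|^{-2/T}\varphi^2\le CT .
\]
Taking $T=\log r$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:2}]
In both (a) and (b) every triple has a non--negative Hamiltonian. So the resonant pairs are disjoint by Lemma~\ref{lem:4}. By R3 and Lemma~\ref{lem:7}, every critical proper subsystem other than a pair has a positive solution with $M(r)\le C\log r$. For a critical pair, $M(r)\le Cr$. Since $\int_2^\infty dr/(r\log r)=\infty$, Theorem~\ref{th:1} shows that
\begin{equation}\label{key}
\text{a cluster } S \text{ with } \nu(S)\le4 \text{ is not bound.}
\end{equation}
Indeed, $\nu(S)\le4$ means exactly that $S$ splits into two critical clusters that are not both pairs. As bound systems are critical, this proves the ``only if'' part of (a).

Critical proper subsystems of four or more particles are bound by R3, so they have $\nu(S)\ge5$ by (\ref{key}). Triples have $\nu(S)\ge4$. Thus Lemma~\ref{lem:5} applies to $H$. If $H$ is critical and $\nu\ge5$, then Lemma~\ref{lem:1} with $\kappa=(\nu-2)/2>1$ gives the rest of (a).

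For (b), note that $\nu\geq3$, so $H\ge|\xi|^{-2}/8$ outside some ball. Choose a radial partition $\chi^2+\tilde\chi^2=1$ such that $\chi$ has compact support, $\chi=1$ on that ball, and the IMS error is at most $|\xi|^{-2}/8$. Then $H\ge\chi(H-C)\chi$. On a ball with Dirichlet boundary conditions $H$ has compact resolvent. So the right side is non--negative on a subspace of finite codimension.
\end{proof}

\section{Examples}\label{sec:4}

All examples come from one construction, in which a light cluster is attached to a heavy one. Fix $0\le v\in C_0^\infty(\R^3)$, $v\ne0$. Let $A$ be a system of $n\ge1$ particles with $H_A\ge0$. Let $B$ be a single particle or a resonant pair, and let $p\in B$. The potentials inside $A$ and $B$ are taken bounded, non--positive and of finite range. Multiply the masses in $A$ by a large number $\Lambda$ and divide its potentials by $\Lambda$. This does not change which subsystems of $A$ are critical or bound. With $a=\{A,B\}$ put
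\[
H(\lambda)=H_a-\lambda\sum_{i\in A}v(r_p-r_i).
\]

\begin{lemma}\label{lem:8}
For large $\Lambda$ there are $0<\lambda_0<\lambda_1$ such that $H(\lambda_0)$ is critical and $H(\lambda_1)\ngeq0$. For $0\le\lambda\le\lambda_1$, all proper subsystems that meet both $A$ and $B$ are non--negative and not critical, and
\begin{equation}\label{convex}
H(\lambda)\ge c(1-\lambda/\lambda_1)W_a-C\jb\xi^{-2}.
\end{equation}
\end{lemma}
\begin{proof}
For $p\in B'\subseteq B$ let $K_{B'}(g)$ be the Hamiltonian of $B'$, including its center of mass motion, in the external potential $-gv(r_p)$. Let $g_{B'}$ be the largest $g$ with $K_{B'}(g)\ge0$. It is positive by Hardy's inequality, and it is finite. If $B$ is a pair, then $g_B<g_{\{p\}}$ by Lemma~\ref{lem:4} with a fixed center. Choose $g_B/n<\lambda_1<\lambda_2$ so that $(n-1)\lambda_2<g_B$, and so that $n\lambda_2<g_{\{p\}}$ if $B$ is a pair.

Let $S=A'\cup B'$ be a proper subsystem meeting both clusters. If $p\notin B'$, then $H_S$ does not depend on $\lambda$. If $p\in B'$, restore the center of mass motion. Then $H_S(\lambda_2)$ becomes the Hamiltonian of $A'$ plus the average over $i\in A'$ of the operators $K_{B'}(|A'|\lambda_2)$ centered at $r_i$. Both terms are non--negative. So in either case $H_S(\lambda_2)\ge0$. Hardy's inequality in $y$ gives $H_S(0)\ge c\jb{\xi_S}^{-2}$. By convexity, $S$ is non--negative and not critical for $\lambda\le\lambda_1$.

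Since $K_B(n\lambda_1)\ngeq0$, a product trial function that confines the particles of $A$ near the origin has negative energy for $H(\lambda_1)$, up to a term $O(1/\Lambda)$. So $H(\lambda_1)\ngeq0$ for large $\Lambda$. By (\ref{rs}) we have $H(\lambda_1)\ge-C\jb\xi^{-2}$, and Hardy's inequality in $y$ gives $H(0)\ge cW_a$. Convexity gives (\ref{convex}).

Let $\lambda_0\in(0,\lambda_1)$ be the largest $\lambda$ with $H(\lambda)\ge0$. If $H(\lambda_0)\ge\varepsilon\jb\xi^{-2}$ for some $\varepsilon>0$, then a convex combination with $H(\lambda_1)$ would give $H(\lambda)\ge0$ for some $\lambda>\lambda_0$. So $H(\lambda_0)$ is critical.
\end{proof}

\emph{1. Four particles with a resonant pair can be bound at zero energy.} Let $B$ be a resonant pair, and let $A$ be two non--interacting particles or a second resonant pair. Then $H(\lambda_0)$ is critical and no triple is. By the Corollary, zero is an eigenvalue.

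\medskip
\emph{2. The hypotheses of Conjecture~1 in \cite{g3} can be met.} Let $\{1,2\}$ be resonant. Using Lemma~\ref{lem:8}, attach particle $3$ to particle $1$ and particle $4$ to particle $2$, so that $\{1,2,3\}$ and $\{1,2,4\}$ are critical. Put $V_{14}=V_{23}=V_{34}=0$. The other two triples are non--negative and not critical, and $\sigma_{ess}(H)=[0,\infty)$. All potentials are bounded, non--positive and of finite range. A virtual level implies critical coupling in the sense of the conjecture (Proposition~1 in \cite{g2}). The conjecture predicts infinitely many negative eigenvalues, but by the Corollary there are finitely many.

\medskip
\emph{3. In Theorem~\ref{th:1}, $L^{3/2,1}$ cannot be replaced by $L^{3/2,q}$ for any $q>1$.} The logarithmic tail below is the analog of the critical tail for one particle in $\R^4$ \cite{hjl}. Take $A=\{3\}$, a resonant pair $B=\{1,2\}$ and $p=1$. Add the repulsion
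\[
V_{23}=\frac2{s^2\log s},\qquad s=(s_0^2+|x_{23}|^2)^{1/2},
\]
where $x_{23}$ is the Jacobi coordinate of the pair $\{2,3\}$. This potential lies in $L^{3/2,q}$ for all $q>1$. For large $s_0$ we still have $H(\lambda_1)+V_{23}\ngeq0$. As in Lemma~\ref{lem:8}, $H(\lambda)+V_{23}$ is critical for some $\lambda<\lambda_1$. By (\ref{convex}), Lemmas~\ref{lem:3} and \ref{lem:6}, and $|x_{23}|\le|\xi|$,
\[
H(\lambda)+V_{23}\ge w:=(1+1.9/\ell)|\xi|^{-2}\quad\text{at infinity.}
\]
For $G=|\xi|^{1-1/T}\ell^{1/2}$, $T\geq2$ and large $|\xi|$ we have $wG^2-|\nabla G|^2\ge|\xi|^{-2/T}/2$. Lemma~\ref{lem:1}(b) with $T\to\infty$ gives $\varphi\in L^2$. So zero is an eigenvalue, although (\ref{test}) holds.

\medskip
\emph{4. Requirement R3 cannot be dropped from Theorem~\ref{th:2}(a).} We apply Lemma~\ref{lem:8} three times.
\begin{itemize}
\item Attaching one particle to two non--interacting ones gives a triple $S$, which is bound by the Corollary.
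\item Attaching one particle to $S$ gives a critical quadruple $Q$, which is resonant by Theorem~\ref{th:1}.
\item Attaching a resonant pair $B$ to $Q$ gives a critical system of six particles.
\end{itemize}
The last system splits into the critical clusters $Q$ and $B$. We show that it is nevertheless bound.

First we work in the configuration space of $Q$, with $a=\{S,\{4\}\}$, and prove that for large $s$
\begin{equation}\label{spread}
E(s):=\inf\sigma\bigl(H_Q+s^{-2}\mathbf 1_{\{|\xi|\ge s\}}\bigr)\ge c_0s^{-2},\qquad 0<c_0\le1 .
\end{equation}
We may assume that $E=E(s)<s^{-2}$. Then there is a normalized ground state $u>0$. Since $H_Q\ge0$, we have $\int_{|\xi|\ge s}u^2\le Es^2$.

The eigenvalue equation gives $(H_a+s^{-2})u\ge-I_au\ge0$. Let $\varphi_S$ be the normalized ground state of $S$ and let $\bar u(y)=\int u\varphi_S\,d\xi_S$. Then $(-\Delta_y+s^{-2})\bar u\ge\int|I_a|u\varphi_S\,d\xi_S$. By Harnack's inequality, the right side has integral at least $cu(0)$ over a fixed ball. Hence $\bar u\ge cu(0)/s$ for $s\le|y|\le2s$, and
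\begin{equation}\label{low}
s\,u(0)^2\le C\int_{|\xi|\ge s}u^2\le CEs^2 .
\end{equation}

Since $H_a\ge|\xi|^{-2}/4$, Lemma~\ref{lem:6} and (\ref{convex}) give $H_Q\ge w:=(1/4-C_1\ell^{-2})|\xi|^{-2}$ at infinity. Take
\[
G=\zeta\,|\xi|^{1/2}(1+|\xi|/s)^{-1/2}e^{2C_1/\ell}
\]
with $R$ large and independent of $s$. Then $G^2\le Cs$, and for $|\xi|\ge2R$
\[
|\xi||\nabla G|/G=\bigl|\tfrac12(1+|\xi|/s)^{-1}-2C_1\ell^{-2}\bigr| .
\]
It follows that $wG^2-|\nabla G|^2$ is non--negative for $|\xi|\ge s$ and at least $1/(16s)$ for $2R\le|\xi|\le s$. So (\ref{agmon}) and Harnack's inequality yield
\[
\int_{|\xi|\le s}u^2\le Cs\,u(0)^2+CEs^2 .
\]
Together with (\ref{low}) this gives $1\le CEs^2$, which is (\ref{spread}).

Now return to the six particles, with $a=\{Q,B\}$, $\xi=(\xi_Q,z)$ and $s=(|z|^2+K)^{1/2}$. For large $K$, Lemma~\ref{lem:3} gives $H_B-\Delta_y\ge(1-c_0/8)s^{-2}$. At fixed $z$ we apply (\ref{spread}) to $H_Q/4\le H_Q$ and obtain
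\[
H_a\ge\Bigl(1+\frac{c_0}8-\frac14\mathbf 1_{\{|\xi_Q|\ge s\}}\Bigr)s^{-2}\ge\frac{1+c_0/8}{|\xi|^2+K}.
\]
The last step uses $|\xi|^2+K\ge2s^2$ where $|\xi_Q|\ge s$. By (\ref{convex}) and Lemma~\ref{lem:6}, the hypothesis of Lemma~\ref{lem:1} holds with $\kappa=(1+c_0/8)^{1/2}>1$. Hence zero is an eigenvalue.

\end{document}
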